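\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\frH}{\mathfrak{H}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{{\lvert #1 \rvert}}
\newcommand{\norm}[1]{{\lVert #1 \rVert}}

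\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\hgt}{ht}

\title{Multiple zeta values and two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Le and Murakami obtained relations among multiple zeta values
by computing quantum invariants of knots with the Drinfeld associator.
We prove that their method is complete:
the colored HOMFLY invariants of two-bridge knots already force
the pentagon and hexagon equations.
By the recent proof of the Deligne--Drinfeld conjecture,
the relations coming from these knots therefore generate
all motivic relations among multiple zeta values.
\end{abstract}

\maketitle

\section{Relations coming from two-bridge knots}
Consider the multiple zeta values (MZVs)
\[\zeta(\bk)=\sum_{m_1>\cdots>m_r>0}\frac{1}{m_1^{k_1}\cdots m_r^{k_r}}\]
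for admissible indices $\bk=(k_1,\ldots,k_r)$, that is,
tuples of positive integers with $k_1\geq 2$.
Put $\abs{\bk}=k_1+\cdots+k_r$.
Let $\frH^0$ be the shuffle algebra over $\Q$, with basis
consisting of $1$ and the symbols $[\bk]$.
Then $[\bk]\mapsto\zeta(\bk)/(2\pi i)^{\abs{\bk}}$ defines
a ring homomorphism $\tilde\zeta\colon\frH^0\to\C$.

Let $\Lambda$ be a commutative $\Q$-algebra.
We call a series $\Phi\in\Lambda\langle\!\langle x,y\rangle\!\rangle$
\emph{normalized} if it is the exponential of a Lie series
without linear terms.
There is a universal normalized series $\Phi_{\mathrm{u}}$,
defined over $\frH^0$, in which the coefficient of
$x^{k_1-1}y\cdots x^{k_r-1}y$ is $(-1)^r[\bk]$ for admissible $\bk$.
A normalized series is an \emph{associator} if it satisfies
the pentagon equation
\begin{equation}\label{eq:pentagon}
\begin{split}
&\Phi(t_{12},t_{23}+t_{24})\,\Phi(t_{13}+t_{23},t_{34})\\
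&\qquad=\Phi(t_{23},t_{34})\,\Phi(t_{12}+t_{13},t_{24}+t_{34})\,
\Phi(t_{12},t_{23})
\end{split}
\end{equation}
and the two hexagon equations for the $R$-matrix $e^{t_{12}/2}$.
Here $t_{ij}=t_{ji}$ ($1\leq i\neq j\leq m$) are the generators of
the Lie algebra $\frt_m$, with relations
$[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices.
Drinfeld \cite{D} proved that $\tilde\zeta(\Phi_{\mathrm{u}})$
is an associator.

Let $\beta$ be a braid on three strands which lies in
the free group generated by $\sigma_1^2$ and $\sigma_2^2$.
Join the first two strands at the bottom, the last two at the top,
and then the two remaining ends.
The result is a knot $K_\beta$ with at most two bridges,
and every two-bridge knot arises in this way \cite[Chapter 12]{BZ}.

Let $R$ be an irreducible finite-dimensional representation of $\gl_N$
with integral highest weight, and put $t=\sum_{i,j}E_{ij}\otimes E_{ji}$.
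We let $x$ and $y$ act on $R\otimes R^*\otimes R$
by $t\otimes 1$ and $1\otimes t$, and use the maps
\begin{alignat*}{2}
\iota&\colon R\to R\otimes R^*\otimes R,&\qquad
v&\mapsto\mathrm{id}_R\otimes v,\\
\pi&\colon R\otimes R^*\otimes R\to R,&\qquad
v\otimes f\otimes v'&\mapsto f(v')v.
\end{alignat*}
For $u\in\Q\langle x,y\rangle$, the endomorphism $\pi u\iota$ of $R$
is a rational scalar, which we denote by $\langle u\rangle_R$.
Given a normalized series $\Phi$, define a homomorphism $\rho_\Phi$
on our free group by
\[\rho_\Phi(\sigma_1^2)=e^x,\qquad
\rho_\Phi(\sigma_2^2)=\Phi^{-1}e^y\Phi,\]
and put
\[Z_\Phi(\beta,R)
=\bigl\langle\bigl(\Phi\,\rho_\Phi(\beta)\bigr)(hx,hy)\bigr\rangle_R
\in\Lambda[[h]].\]
The following is a special case of the theorems of Le and Murakami
on the Kontsevich integral.

\begin{thm}[\cite{LM3}]\label{thm:LM}
If $\Phi$ is an associator, then $Z_\Phi(\beta,R)$ is a series
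$Z(\beta,R)\in\Q[[h]]$ which does not depend on $\Phi$. In fact,
\[Z(\beta,R)=\frac{\dim R}{\dim_qR}\,J_R(K_\beta)\qquad(q=e^h).\]
Here $J_R$ is the colored HOMFLY invariant, i.e., the quantum
$\gl_N$-invariant for the blackboard framing,
normalized to be $1$ on the trivial knot.
\end{thm}

It is enough to know this for $\Lambda=\C$, because the coordinate ring
of the scheme of associators is a polynomial ring over $\Q$ \cite{D}.
By the theorem, the coefficients of the series
\begin{equation}\label{eq:knotrel}
Z_{\Phi_{\mathrm{u}}}(\beta,R)-Z(\beta,R)\in\frH^0[[h]]
\end{equation}
lie in the kernel of $\tilde\zeta$.
We call them the \emph{two-bridge relations},
and write $I$ for the ideal of $\frH^0$ which they generate
as $\beta$, $N$ and $R$ vary.

\begin{exa}
For the trivial braid and $R=\C^N$, one gets the relation of \cite{LM1}:
\[1-(N^2-1)\sum_{\bk}(-1)^{\dep(\bk)}N^{\abs{\bk}-2\hgt(\bk)}
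\zeta(\bk)\Bigl(\frac{h}{2\pi i}\Bigr)^{\abs{\bk}}
=\frac{N\sinh(h/2)}{\sinh(Nh/2)}.\]
Here $\dep(\bk)=r$, and $\hgt(\bk)$ is the number of $k_j\geq 2$.
The terms in $h^2$ and $h^3$ say that $\zeta(2)=\pi^2/6$ and
$\zeta(2,1)=\zeta(3)$.
\end{exa}

Further families of relations were extracted from knot invariants
in \cite{LM2,T,IT}, and Furusho \cite{F2} showed that
relations of this origin follow from the associator relations.
This leaves the question of how many relations among MZVs
knot theory accounts for.
To our knowledge, the converse of Furusho's result was open even if
all knots and all weight systems are allowed.
We prove it in the following strong form.

\begin{thm}\label{thm:main}
Let $\Phi$ be a normalized series over a commutative $\Q$-algebra.
If $Z_\Phi(\beta,R)=Z(\beta,R)$ for all $\beta$, $N$ and $R$,
then $\Phi$ is an associator.
Hence $I$ is equal to the ideal defined by
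the pentagon and hexagon equations.
\end{thm}

\begin{rem}
The usual topological source of \eqref{eq:pentagon} is
the braid group on four strands \cite{D,LS}.
The definition of $Z_\Phi$ uses only three strands,
and the pentagon corresponds to no move between our diagrams.
It will appear as a consequence of the coboundary equation \eqref{eq:dH}.
\end{rem}

Theorem \ref{thm:main} rests on a linear statement.
Let $\frf$ be the free Lie algebra over $\Q$ on $x$ and $y$.
For $\psi\in\frf$, let $D_\psi$ be the derivation of $\Q\langle x,y\rangle$
with
\[D_\psi(x)=0,\qquad D_\psi(y)=[y,\psi].\]
The Casimir element is positive on every nontrivial constituent
of $R\otimes R^*$. So there is a polynomial $p_R$ over $\Q$ such that
$p_R(x)$ acts on $R\otimes R^*\otimes R$ as the projection onto
$\mathrm{id}_R\otimes R$.
For $u\in\Q\langle x,y\rangle$, we define the scalar $\varphi_R(u)$ by
\[p_R(x)\,u\,\iota=\varphi_R(u)\,\iota.\]

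We use two facts about the graded Grothendieck--Teichm\"uller Lie algebra
$\grt\subset\frf$.
\begin{enumerate}
\item[(A)] (Drinfeld \cite[\S5]{D}.)
There is an associator over $\Q$, and the pro-unipotent group
$\mathrm{GRT}_1$ attached to $\grt$ acts simply transitively
on the associators.
For an associator $\Phi_0$ over $\Lambda$ and $\psi\in\frf\otimes\Lambda$
of degree $n$, there is an associator which agrees with $\Phi_0+\psi$
up to degree $n$ if and only if $\psi\in\grt\otimes\Lambda$.
\item[(B)] (Furusho \cite{F1}.)
A homogeneous $\psi\in\frf$ of degree at least $3$ lies in $\grt$
if it satisfies, in $\frt_4$,
\begin{equation}\label{eq:linpent}
\begin{split}
&\psi(t_{12},t_{23}+t_{24})+\psi(t_{13}+t_{23},t_{34})\\
&\quad=\psi(t_{23},t_{34})+\psi(t_{12}+t_{13},t_{24}+t_{34})
+\psi(t_{12},t_{23}).
\end{split}
\end{equation}
\end{enumerate}

\begin{thm}\label{thm:linear}
Let $\psi\in\frf$ be homogeneous of degree $n\geq 2$.
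If $\varphi_R\circ D_\psi=0$ for all $N$ and $R$, then $\psi\in\grt$.
\end{thm}

This is proved in \S2 and \S3.

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:linear}]
Suppose that $\Phi$ agrees with an associator $\Phi_0$ in degrees
less than $n$. For $n=2$, any associator will do.
The degree $n$ part $\psi$ of $\Phi-\Phi_0$ is a Lie polynomial.

Take a word $u$ in $x,y$ of length $m$, and replace its letters by
$\sigma_1^2-1$ and $\sigma_2^2-1$ respectively.
This gives an element $\hat u$ of the group algebra, and
\[\Phi\,\rho_\Phi(\hat u)-\Phi_0\,\rho_{\Phi_0}(\hat u)
=\psi u+D_\psi(u)+(\text{terms of degree}>m+n).\]
Since $Z_\Phi=Z=Z_{\Phi_0}$, it follows that
\[\langle\psi u+D_\psi(u)\rangle_R=0
\qquad\text{for all }u\in\Q\langle x,y\rangle.\]
The case $u=1$ gives $\langle\psi\rangle_R=0$.
Now replace $u$ by $p_R(x)u$.
As $D_\psi(x)=0$ and $\langle 1\rangle_R=1$, we obtain
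\[0=\langle\psi\rangle_R\,\varphi_R(u)+\varphi_R(D_\psi u)
=\varphi_R(D_\psi u).\]
These are linear conditions on $\psi$ with rational coefficients,
so Theorem \ref{thm:linear} shows that $\psi\in\grt\otimes\Lambda$.
By (A), $\Phi$ agrees with an associator up to degree $n$.
Thus $\Phi$ satisfies the pentagon and hexagon equations in every degree.
The statement on $I$ follows from this and Theorem \ref{thm:LM}.
\end{proof}

Let $\cH$ be the graded algebra of motivic MZVs $\zeta^{\mathfrak m}(\bk)$.
Brown \cite{B} proved that
\begin{equation}\label{eq:Brown}
\cH\cong\Q\langle f_3,f_5,f_7,\ldots\rangle\otimes\Q[\zeta^{\mathfrak m}(2)].
\end{equation}
Dividing by powers of $2\pi i$ corresponds to passing to
$\cH'=\cH/(24\zeta^{\mathfrak m}(2)+1)$.
The Deligne--Drinfeld conjecture states that $\grt$ is a free Lie algebra
with one generator in each odd degree $\geq 3$.
Its proof was recently completed in \cite{O}; see also \cite{H,W}.

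\begin{crl}\label{cor:motivic}
The kernel of the map $\frH^0\to\cH'$,
$[\bk]\mapsto\zeta^{\mathfrak m}(\bk)$, is $I$.
In particular, a homogeneous element of $\frH^0$ is a relation
among motivic MZVs if and only if it lies in the ideal generated by
the two-bridge relations.
\end{crl}
\begin{proof}
The motivic MZVs satisfy the associator relations
(see \cite[Chapter 25]{A}), so we have a surjection $\frH^0/I\to\cH'$.
Let $c_n$ be the number of words in $f_3,f_5,\ldots$ of weight at most $n$.
By \eqref{eq:Brown}, the elements of $\frH^0$ of weight at most $n$
span a space of dimension $c_n$ in $\cH'$.

By Theorem \ref{thm:main} and (A), the choice of a rational associator
identifies $\frH^0/I$ with the coordinate ring of $\mathrm{GRT}_1$.
Under this identification, $[\bk]$ becomes a function of weight at most
$\abs{\bk}$. By the Deligne--Drinfeld theorem, the functions of weight
at most $n$ form a space of dimension $c_n$.
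Hence the surjection is injective.
The last statement holds because each graded piece of $\cH$
injects into $\cH'$.
\end{proof}

\section{Poisson brackets of cyclic words}
This section gives an algebraic criterion for $\psi$ to lie in $\grt$.
The use of the following Lie algebra in the study of $\grt$
goes back to Drinfeld \cite[\S6]{D} and Alekseev--Torossian \cite{AT}.

\begin{dfn}
\begin{enumerate}
\item Put $\cA_m=\Q\langle X_1,\ldots,X_m\rangle$, and let
$\cT_m=\cA_m/[\cA_m,\cA_m]$ be the space of \emph{cyclic words}.
The class of $a\in\cA_m$ is written $\tr(a)$.
We also regard elements of $\cT_m$ as functions of $m$ square matrices
of any size.
\item The \emph{cyclic derivative} $\partial_i\colon\cT_m\to\cA_m$ sends
the class of a word $a$ to $\sum_{a=uX_iv}vu$.
Thus $dF=\sum_i\tr(\partial_iF\,dX_i)$ on matrices, and
\begin{equation}\label{eq:inv}
\sum_i[X_i,\partial_iF]=0.
\end{equation}
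\item For $F\in\cT_m$, let $\delta_F$ be the derivation of $\cA_m$
with $\delta_FX_i=[X_i,\partial_iF]$. We put
\[\{F,G\}=\delta_FG=\sum_i\tr\bigl(X_i[\partial_iF,\partial_iG]\bigr).\]
\end{enumerate}
\end{dfn}

The coefficients of $F\in\cT_m$ can be read from its values as follows.
Let $A,Z_1,\ldots,Z_{m-1}$ be any basis of the span of the $X_i$,
and evaluate $F$ on matrices with $A=\diag(\alpha_1,\ldots,\alpha_N)$.
For a sequence $\eps=(\eps_1,\ldots,\eps_l)$ with $1\leq l\leq N$,
let $F_\eps(\alpha_1,\ldots,\alpha_l)$ be the coefficient of the monomial
\begin{equation}\label{eq:cycle}
(Z_{\eps_1})_{12}(Z_{\eps_2})_{23}\cdots(Z_{\eps_l})_{l1}.
\end{equation}
The coefficient of $\alpha_1^{e_1}\cdots\alpha_l^{e_l}$ in $F_\eps$ is
a positive multiple of the coefficient of
$\tr(A^{e_1}Z_{\eps_1}\cdots A^{e_l}Z_{\eps_l})$ in $F$.
So $F_\eps=0$ exactly when no cyclic word of this form occurs in $F$.

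In particular, $F$ is determined by its values on matrices.
There $\{\,,\}$ is the Lie--Poisson bracket of $\gl_N^{\oplus m}$,
so $\cT_m$ is a Lie algebra. The elements $\tr(X_i^2)$ are central.

\begin{prp}\label{prp:basic}
\begin{enumerate}
\item There is a Lie homomorphism $\frt_m\to\cT_m$, $w\mapsto H_w$,
with $H_{t_{ij}}=\tr(X_iX_j)$. For $m=4$, it is injective on
the subalgebra generated by $t_{14},t_{24},t_{34}$.
\item For disjoint, possibly empty, subsets $S_1,S_2,S_3$ of
$\{1,\ldots,m\}$, the substitution $X_j\mapsto\sum_{i\in S_j}X_i$ is
a Lie homomorphism $\cT_3\to\cT_m$.
\item If $p,q\in\cA_2$ are homogeneous of degree $n$ and
$[X_1,p]+[X_2,q]=0$, then $p=\partial_1G$ and $q=\partial_2G$
for some $G\in\cT_2$ of degree $n+1$ (cf.\ \cite{V}).
\item If $F\in\cT_3$ commutes with $\tr(X_1X_2)$, then
\[F=G_1(X_1,X_2)+G_2(X_1+X_2,X_3)\]
for some $G_1,G_2\in\cT_2$.
\end{enumerate}
\end{prp}
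\begin{proof}
(1) The derivation attached to $\tr(X_iX_j)$ kills $X_i+X_j$ and
all the other generators. This gives the relations of $\frt_m$.
For a Lie polynomial $w(t_{14},t_{24},t_{34})$, induction on the degree
shows that $H_w=\tr\bigl(X_4\,w(X_1,X_2,X_3)\bigr)$ modulo terms of
higher degree in $X_4$. Injectivity follows.

(2) This is the chain rule.

(3) The hypothesis says that $g=X_1p+X_2q$ is invariant under
cyclic rotation of words. Take $G=\tr(g)/(n+1)$.

(4) Use the basis $A=X_1+X_2$, $Z_1=X_1$, $Z_2=X_3$.
The derivation attached to $\tr(X_1X_2)$ kills $A$ and $Z_2$,
and sends $Z_1$ to $[Z_1,A]$. So it multiplies $F_\eps$ by $-\omega_\eps$,
where
\begin{equation}\label{eq:omega}
\omega_\eps=\sum_{j:\,\eps_j=1}(\alpha_j-\alpha_{j+1}),
\qquad\alpha_{l+1}=\alpha_1.
\end{equation}
This linear form is nonzero unless $\eps$ is constant.
Hence no cyclic word in $F$ contains both $Z_1$ and $Z_2$.
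\end{proof}

From now on, we map $\frf$ to $\frt_3$ by $x\mapsto t_{12}$ and
$y\mapsto t_{23}$. If $w\in\frf$ has degree $n$,
then $H_w\in\cT_3$ has degree $n+1$.

\begin{dfn}
For $w\in\frf$, we define a combination of cyclic words
in two letters $P,Q$ by
\[M(w)=H_w(P,-P,Q).\]
\end{dfn}

For example, $M(x)=-\tr(P^2)$ and $M(y)=-\tr(PQ)$.

\begin{prp}\label{prp:M}
Let $w,w'\in\frf$.
\begin{enumerate}
\item If $w$ has no linear term, then $M(w)$ vanishes on
commuting matrices.
\item $M(w)$ is invariant under reversal of words.
\item We have
\[M\bigl([w,[w',x]]\bigr)
=\tr\bigl([Q,\partial_QM(w)]\,[Q,\partial_QM(w')]\bigr).\]
\end{enumerate}
\end{prp}
\begin{proof}
(1) Every bracket $\{F,G\}$ vanishes on commuting matrices.

(2) Let $w$ have degree $n$. Reversal changes the sign of the bracket,
so it multiplies $H_w$ by $(-1)^{n-1}$.
It therefore suffices to show that $M(w)=0$ for even $n$.
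By \eqref{eq:inv}, the kernel of the substitution $X_4=-X_1-X_2-X_3$
is a Lie ideal of $\cT_4$, with quotient $\cT_3$.
Hence the permutation $(12)(34)$ induces an automorphism of $\cT_3$.
It fixes $H_x$, and it sends $H_y$ to
\[\tr(X_1X_4)=H_y+\tfrac12\tr(X_2^2+X_3^2-X_1^2-X_4^2).\]
The last term is central, so the automorphism fixes $H_w$ for $n\geq 2$.
Thus $M(w)=H_w(-P,P,-Q)=(-1)^{n+1}M(w)$.

(3) Put $B=X_1+X_2$. Then $H_x=\frac12\tr(B^2)$ modulo the center, so
\[\{F,\{G,H_x\}\}=\tr(\delta_FB\cdot\delta_GB)+\tr(B\,\delta_F\delta_GB).\]
By \eqref{eq:inv}, we have $\delta_FB=-[X_3,\partial_3F]$. Now put $B=0$.
\end{proof}

\begin{prp}\label{prp:criterion}
Let $\psi\in\frf$ be homogeneous of degree $n\geq 2$. If
\[M\bigl(D_\psi((\ad y)^jx)\bigr)=0\qquad\text{for all }j\geq 0,\]
then $\psi\in\grt$.
\end{prp}
\begin{proof}
Put $E=H_\psi$ and $A=X_2+X_3$, and write $X^s=e^{sA}Xe^{-sA}$.
Modulo an inner derivation, $\delta_{H_y}$ is the derivation which
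sends $X_1$ to $[A,X_1]$ and kills $X_2$ and $X_3$.
Hence $\exp(s\ad H_y)F=F(X_1^s,X_2,X_3)$ for $F\in\cT_3$. Since
\[D_\psi\bigl((\ad y)^jx\bigr)=(\ad y)^j[\psi,x]-[\psi,(\ad y)^jx],\]
the hypothesis says that
\[\{E,H_x\}(X_1^s,X_2,X_3)=\delta_E\tr(X_1^sX_2)
\quad\text{at }(X_1,X_2,X_3)=(P,-P,Q).\]
At this point, let $a_i$ be the value of $\partial_iE$ and
$b$ the value of $\delta_EA$. By \eqref{eq:inv},
\begin{equation}\label{eq:b}
b=-[P,a_2]+[Q,a_3]=-[P,a_1].
\end{equation}
Using $\delta_E(e^{sA})e^{-sA}=\int_0^sb^r\,dr$, we get
\begin{equation}\label{eq:key}
\begin{split}
\{E,H_x\}(P^s,-P,Q)
={}&-\tr\bigl([P,a_1]^sP\bigr)-\tr\bigl(P^s[P,a_2]\bigr)\\
&-\int_0^s\tr\bigl(b^r[P^s,P]\bigr)\,dr.
\end{split}
\end{equation}

\emph{Step 1: $b=[A,c]$ for some $c\in\Q\langle P,Q\rangle$.}
We use $A=Q-P$ and $P$ as free variables, and evaluate \eqref{eq:key}
on matrices, with $A=\diag(\alpha_1,\ldots,\alpha_N)$ and
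algebraically independent $\alpha_i$.
The diagonal entries of $b$ contribute to the integral the term
\[s\sum_{i\neq j}(b_{ii}-b_{jj})P_{ij}P_{ji}\,e^{s(\alpha_i-\alpha_j)}.\]
All other terms of \eqref{eq:key} are linear combinations of
exponentials $e^{\gamma s}$ with coefficients independent of $s$.
So this term vanishes, and $b_{ii}=b_{jj}$ identically in $P$.
As $\tr b=0$ by \eqref{eq:b}, we have $b_{11}=0$.

Encode the part of $b$ of degree $l\geq 1$ in $P$ by a polynomial
$g(v_0,\ldots,v_l)$, where $v_0^{e_0}\cdots v_l^{e_l}$ stands for
$A^{e_0}PA^{e_1}\cdots PA^{e_l}$.
For $N\geq l$, the coefficient of $P_{12}P_{23}\cdots P_{l1}$ in $b_{11}$ is
$g(\alpha_1,\ldots,\alpha_l,\alpha_1)$.
Thus $g$ is divisible by $v_0-v_l$.
Multiplication by $v_0-v_l$ corresponds to $\ad A$,
and $b$ has no part of degree $0$ in $P$.
This gives $c$, which we take homogeneous of degree $n$.

\emph{Step 2: there are $G_1,\ldots,G_4\in\cT_2$ of degree $n+1$ with}
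\begin{equation}\label{eq:four}
\begin{split}
E={}&G_1(X_1,X_2)+G_2(X_1+X_2,X_3)\\
&+G_3(X_2,X_3)+G_4(X_1,X_2+X_3).
\end{split}
\end{equation}
Since $\int_0^sb^r\,dr=c^s-c$, the identity \eqref{eq:key} becomes
\begin{equation}\label{eq:key2}
\{E,H_x\}(P^s,-P,Q)
=-\tr\bigl([P,a_1-c]^sP\bigr)-\tr\bigl(P^s[P,a_2-c]\bigr).
\end{equation}
By \eqref{eq:b}, we have
\[[-P,a_2-c]+[Q,a_3-c]=0,\qquad[P,a_1]+[A,c]=0.\]
By Proposition \ref{prp:basic} (3), there is $G_3$ whose cyclic derivatives
at $(-P,Q)$ are $a_2-c$ and $a_3-c$, and there is $G_4$ whose cyclic
derivatives at $(P,A)$ are $a_1$ and $c$. Now
\begin{align*}
\{G_3(X_2,X_3),H_x\}&=\tr\bigl(X_1\,[X_2,(\partial_1G_3)(X_2,X_3)]\bigr),\\
\{G_4(X_1,A),H_x\}
&=\tr\bigl([X_1,(\partial_1G_4-\partial_2G_4)(X_1,A)]\,X_2\bigr).
\end{align*}
At $(P^s,-P,Q)$, these are the two terms on the right of \eqref{eq:key2}.
So, if we put
\[F=E-G_3(X_2,X_3)-G_4(X_1,A),\qquad\Theta=\{F,H_x\},\]
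then $\Theta(P^s,-P,Q)=0$.

Write $\Theta$ in the basis $A$, $Z_1=X_1$, $Z_2=X_2$. Since
$\Theta=\tr\bigl([X_1,X_2](\partial_2F-\partial_1F)\bigr)$,
each of its cyclic words contains both $Z_1$ and $Z_2$.
The coefficient of $P_{12}P_{23}\cdots P_{l1}$ in $\Theta(P^s,-P,Q)$
is therefore
\[\sum_\eps\pm\Theta_\eps(\alpha_1,\ldots,\alpha_l)\,e^{s\omega_\eps},\]
where $\eps$ runs over the non-constant sequences in $\{1,2\}^l$.
For these sequences, the linear forms \eqref{eq:omega} are distinct.
Hence $\Theta=0$, and Proposition \ref{prp:basic} (4) gives \eqref{eq:four}.

\emph{Step 3: the pentagon.}
Each $G_j(X,Y)$ is the sum of multiples of $\tr(X^{n+1})$ and $\tr(Y^{n+1})$
and of an element which vanishes both for $X=0$ and for $Y=0$.
We remove these multiples from $G_2$ and $G_4$,
moving the powers of $X_1+X_2$ and $X_2+X_3$ into $G_1$ and $G_3$,
and then remove them from $G_1$ and $G_3$.
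So we may assume that $G_j(X,0)=G_j(0,Y)=0$, at the cost of adding
a sum $\sum_{i=1}^3\gamma_i\tr(X_i^{n+1})$ to \eqref{eq:four}.

By Proposition \ref{prp:basic} (2), $E$ vanishes whenever one of the $X_i$
is $0$. Setting two variables equal to $0$, we find $\gamma_i=0$.
Setting one variable equal to $0$, we find
$G_2+G_3=G_2+G_4=G_1+G_4=0$. With $G=G_1$, this means
\begin{equation}\label{eq:dH}
E=G(X_1,X_2)+G(X_1+X_2,X_3)-G(X_2,X_3)-G(X_1,X_2+X_3).
\end{equation}

Let $w\in\frt_4$ be the difference of the two sides of \eqref{eq:linpent}.
By Proposition \ref{prp:basic} (2), $H_w$ is equal to
\begin{multline*}
E(X_1,X_2,X_3+X_4)+E(X_1+X_2,X_3,X_4)\\
-E(X_2,X_3,X_4)-E(X_1,X_2+X_3,X_4)-E(X_1,X_2,X_3).
\end{multline*}
After substituting \eqref{eq:dH}, the twenty terms cancel in pairs.
Moreover, $w$ vanishes when all $t_{i4}$ are set to $0$.
So it lies in the ideal generated by the $t_{i4}$,
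which is also the subalgebra generated by them.
Proposition \ref{prp:basic} (1) gives $w=0$.
If $n\geq 3$, then $\psi\in\grt$ by (B).

If $n=2$, then $\psi=\gamma[x,y]$ and $E=\gamma\tr([X_2,X_1]X_3)$.
Cyclic words of length $3$ in two letters are invariant under reversal,
and hence so is the right side of \eqref{eq:dH}.
But reversal changes the sign of $E$. Therefore $\psi=0$.
\end{proof}

\begin{rem}
That every $\psi\in\grt$ satisfies an equation of the form \eqref{eq:dH}
is shown in \cite[\S4]{AT}, in the language of derivations.
The proof above runs in the opposite direction.
\end{rem}

\section{Large highest weights}
Let $\psi$ be as in Theorem \ref{thm:linear}, and put $D=D_\psi$.
By Proposition \ref{prp:criterion}, it remains to prove that
\begin{equation}\label{eq:goal}
M(Dw)=0\qquad\text{for all }w\in\frf.
\end{equation}
Large representations will give only averages of the functions $M(w)$
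over a conjugacy class. The work lies in removing the average.

Fix $N\geq 2$ and algebraically independent real numbers
$\lambda_1,\ldots,\lambda_N$, and put $P=\diag(\lambda_1,\ldots,\lambda_N)$.
Let $\cO$ be the orbit of $P$ under conjugation by $U(N)$,
with its invariant probability measure.
We regard $M(w)$ as a function of $Q\in\cO$.
By Proposition \ref{prp:M} (2), it is real-valued and invariant under
$Q\mapsto\overline{Q}$.
It is also invariant under conjugation by diagonal unitary matrices.
Let $\cF$ be the $\R$-algebra of functions on $\cO$ generated by
all the $M(w)$.

\subsection{A derivation preserving the measure and the metric}
Let $(Y_a)$ be a basis of the skew-Hermitian matrices with
$-\tr(Y_aY_b)=\delta_{ab}$. These matrices act on $\cO$ as
vector fields $Q\mapsto[Y_a,Q]$. We put
\[\Gamma(f,g)=\sum_a(Y_af)(Y_ag).\]

\begin{prp}\label{prp:xi}
The algebra $\cF$ is closed under $\Gamma$.
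It has a derivation $\xi$ such that $\xi M(w)=M(Dw)$ for $w\in\frf$, and
\begin{equation}\label{eq:xi}
\int_\cO\xi f=0,\qquad
\xi\,\Gamma(f,g)=\Gamma(\xi f,g)+\Gamma(f,\xi g)
\end{equation}
for $f,g\in\cF$.
\end{prp}
\begin{proof}
The scalar $\varphi_R(u)$ is obtained by applying the functional
\begin{equation}\label{eq:functional}
u_1\otimes u_2\otimes u_3\longmapsto
\frac{\tr_R\bigl(u_1S(u_2)\bigr)}{\dim R}\cdot\frac{\tr_R(u_3)}{\dim R}
\end{equation}
to the image of $u$ in $U(\gl_N)^{\otimes 3}$, where $S$ is the antipode.
We view symbols for the Poincar\'e--Birkhoff--Witt filtration as
functions of matrices, by the trace pairing.

Let $R$ have highest weight $\mu$ and unit highest weight vector $v$.
For $a\in U(\gl_N)$ of filtration degree at most $e$, Schur's lemma gives
\[\frac{\tr_R(a)}{\dim R}=\int_{U(N)}(g^{-1}ag\,v,v)\,dg.\]
This is a polynomial in $\mu$ of degree at most $e$.
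Its part of degree $e$ is the average of the symbol of $a$
over the orbit $\cO_\mu$ of $\diag(\mu)$.
So, for an element of $U(\gl_N)^{\otimes 3}$ of filtration degree
at most $d$ with symbol $F$, the value of \eqref{eq:functional} is
a polynomial in $\mu$ whose part of degree $d$ is
\[\int_{\cO_\mu}\int_{\cO_\mu}F(P',-P',Q)\,dP'\,dQ.\]

The image of an element $w\in\frf$ of degree $m$ has filtration degree
at most $m+1$ and symbol $H_w$.
We apply the above to $D(w_1\cdots w_r)$, for homogeneous $w_j\in\frf$.
By hypothesis, the resulting polynomial vanishes at all dominant
integral weights. So it is zero, and so is its top part.
Putting $\mu=\lambda$ and using invariance under conjugation, we get
\begin{equation}\label{eq:average}
\sum_{j=1}^r\int_\cO M(w_1)\cdots M(Dw_j)\cdots M(w_r)=0.
\end{equation}

Extend $D$ to a derivation of the symmetric algebra of $\frf\otimes\R$,
and $M$ to an algebra homomorphism from it onto $\cF$.
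Then \eqref{eq:average} says that $\int_\cO M(Du)=0$ for all $u$
in this algebra. If $M(u)=0$ on $\cO$, then
\[\int_\cO M(Du)^2=\int_\cO M\bigl(D(u\,Du)\bigr)=0,\]
so $M(Du)=0$ on $\cO$. Thus $D$ descends to a derivation $\xi$ of $\cF$,
which satisfies the first identity in \eqref{eq:xi}.

Finally, $Y_aM(w)=\tr\bigl(Y_a[Q,\partial_QM(w)]\bigr)$.
By Proposition \ref{prp:M} (3), it follows that
\[\Gamma\bigl(M(w),M(w')\bigr)=-M\bigl([w,[w',x]]\bigr).\]
Hence $\cF$ is closed under $\Gamma$.
Since $Dx=0$, the second identity in \eqref{eq:xi} holds for
the generators of $\cF$. The difference of its two sides is
a derivation in each of $f$ and $g$, so it holds on all of $\cF$.
\end{proof}

\subsection{The first eigenspace of the Laplacian}
Put $V=\tr(PQ)=-M(y)$.

\begin{prp}\label{prp:V}
We have $\xi V=0$.
\end{prp}
\begin{proof}
The operator $\Delta=-\sum_aY_a^2$ acts on a constituent of $L^2(\cO)$
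of highest weight $\mu$ by the scalar
\[\sum_i\mu_i^2+\sum_{i<j}(\mu_i-\mu_j).\]
Here $\sum_i\mu_i=0$. If $\mu\neq 0$, then the first sum is at least $2$
and the second is at least $(N-1)(\mu_1-\mu_N)\geq 2(N-1)$.
So the least positive eigenvalue of $\Delta$ is $2N$,
and it occurs only for $\mu=(1,0,\ldots,0,-1)$.

Write $Q=gPg^{-1}$ with $g\in U(N)$.
The eigenfunctions for $2N$ which are invariant under the diagonal torus
are matrix coefficients between zero weight vectors of
the adjoint representation.
Together with the constants, they span the same space as
the functions $\abs{g_{ij}}^2$.
In particular, $V=\sum_{i,j}\lambda_i\lambda_j\abs{g_{ij}}^2$ satisfies
$\Delta V=2NV+\text{const}$.

For $f\in\cF$, the identities \eqref{eq:xi} now give
\[\int_\cO\Gamma(\xi V,f)=-\int_\cO\Gamma(V,\xi f)
=-2N\int_\cO V\,\xi f=2N\int_\cO(\xi V)f.\]
Take $f=\xi V$. This function has mean zero and attains equality in
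the inequality $\int_\cO\Gamma(f,f)\geq 2N\int_\cO f^2$.
Hence it lies in the eigenspace for $2N$, and
\[\xi V=\sum_{i,j}c_{ij}\abs{g_{ij}}^2\]
for some constants $c_{ij}$.
By Proposition \ref{prp:M} (1), $\xi V=-M(Dy)$ vanishes
when $g$ is a permutation matrix.
By Birkhoff's theorem, the doubly stochastic matrix $(\abs{g_{ij}}^2)$ is
a convex combination of permutation matrices. So $\xi V=0$.
\end{proof}

\subsection{Expansion at the maximum}
On $\cO$, we have $V=\tr(P^2)-\frac12\tr\bigl((Q-P)^2\bigr)$.
So $V$ attains its maximum only at $Q=P$, and this maximum is nondegenerate.
The entries $z_{ij}=Q_{ij}$ for $i\neq j$, with $z_{ji}=\overline{z_{ij}}$,
are local coordinates there, and $Q_{ii}=\lambda_i+O(\abs{z}^2)$.
Let $\ord f$ be the order of vanishing of $f\in\cF$ at $P$.
It is finite for $f\neq 0$, since $f$ is analytic and $\cO$ is connected.

For $\tau>0$, we use the inner product
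\[(f,g)_\tau=\int_\cO fg\,e^{\tau V}\Big/\int_\cO e^{\tau V}\]
and its norm $\norm{\cdot}_\tau$.
By Laplace's method, for $f\neq 0$ there is a constant $C_f>0$ with
\begin{equation}\label{eq:Laplace}
\norm{f}_\tau^2\sim C_f\,\tau^{-\ord f}\qquad(\tau\to\infty).
\end{equation}
By Proposition \ref{prp:V} and \eqref{eq:xi}, the integral of
$\xi(fg)V^j$ vanishes for all $j\geq 0$. Hence
\begin{equation}\label{eq:skew}
(\xi f,g)_\tau=-(f,\xi g)_\tau.
\end{equation}

\begin{prp}\label{prp:order}
Let $f\in\cF$.
\begin{enumerate}
\item We have $\ord(\xi f)\geq\ord f$.
\item If $\ord(\xi f)\geq N$, then the monomial
$z_{12}z_{23}\cdots z_{N1}$ does not occur in the Taylor series
of $\xi f$ at $P$.
\end{enumerate}
\end{prp}
\begin{proof}
(1) We may assume that $\xi f\neq 0$. By \eqref{eq:skew} and
the Cauchy--Schwarz inequality,
\[\norm{\xi^{j+1}f}_\tau^2\leq\norm{\xi^jf}_\tau\,\norm{\xi^{j+2}f}_\tau.\]
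So no $\xi^jf$ is zero, and \eqref{eq:Laplace} shows that the sequence
$\ord(\xi^jf)$ ($j\geq 0$) is concave.
An infinite concave sequence of nonnegative numbers is nondecreasing.

(2) The operator $L=-\Gamma(V,\cdot\,)$ preserves $\cF$.
It commutes with $\xi$, by \eqref{eq:xi} and Proposition \ref{prp:V}.
It is the derivative along the double bracket vector field
$Q\mapsto[[Q,P],Q]$ of Brockett \cite{Br}.
This vector field vanishes at $P$, and its linear part is
\[\sum_{i\neq j}(\lambda_i-\lambda_j)^2z_{ij}\frac{\partial}{\partial z_{ij}}.\]
Thus $L$ acts on the space $J$ of Taylor series modulo terms of
degree greater than $N$.
This action is triangular in the basis of monomials,
and diagonal on the monomials of degree $N$.

Let $\kappa$ be the eigenvalue of $z_*=z_{12}z_{23}\cdots z_{N1}$.
The numbers $(\lambda_i-\lambda_j)^2$ for $i<j$ are linearly independent
over $\Q$. So the monomials with diagonal entry $\kappa$ are those
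obtained from $z_*$ by conjugating some of its factors.
They all have degree $N$, and hence they span the generalized eigenspace
of $L$ on $J$ for $\kappa$.
Among them, only $z_*$ and $\overline{z_*}$ are invariant under
the diagonal torus.
Since the elements of $\cF$ are also invariant under
$Q\mapsto\overline{Q}$, the image of $\cF$ in $J$ meets this eigenspace
inside the line spanned by $\operatorname{Re}z_*$.

Choose a real polynomial $p$ such that $p(L)$ is the spectral projection
of $J$ onto this eigenspace, and put $f_1=p(L)f\in\cF$. In $J$, we have
\[f_1=\gamma\operatorname{Re}z_*,\qquad
\xi f_1=p(L)\,\xi f=\gamma'\operatorname{Re}z_*\]
for some $\gamma,\gamma'\in\R$.
Suppose that $z_*$ occurs in $\xi f$. As $\ord(\xi f)\geq N$,
we then have $\gamma'\neq 0$, and (1) shows that $\gamma\neq 0$.
So $\ord f_1=N$, while $\xi f_1-(\gamma'/\gamma)f_1$ has larger order.
By \eqref{eq:Laplace},
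\[\frac{(f_1,\xi f_1)_\tau}{\norm{f_1}_\tau^2}
\longrightarrow\frac{\gamma'}{\gamma}\neq 0\qquad(\tau\to\infty).\]
This contradicts \eqref{eq:skew}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Suppose that \eqref{eq:goal} fails, so that $F=M(Dw)$ is
a nonzero combination of cyclic words for some $w\in\frf$.
Write $F$ in the letters $P$ and $Z=Q-P$,
and let $l$ be the least degree in $Z$ which occurs.
The cyclic words $\tr(P^j)$ and $\tr(P^jZ)$ are linearly independent
as functions of commuting matrices.
So $l\geq 2$ by Proposition \ref{prp:M} (1).

Apply the results of this section with $N=l$.
The restriction of $F$ to $\cO$ is $\xi M(w)$, and it has order
at least $N$ at $P$.
The diagonal entries of $Z$ vanish to order two.
Hence the Taylor coefficient of $z_{12}z_{23}\cdots z_{N1}$ is
$F_\eps(\lambda_1,\ldots,\lambda_N)$ for $\eps=(1,\ldots,1)$,
in the notation of \eqref{eq:cycle}.
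This is the value of a nonzero rational polynomial at
algebraically independent numbers, so it is not zero.
That contradicts Proposition \ref{prp:order} (2).

Thus \eqref{eq:goal} holds, and $\psi\in\grt$ by
Proposition \ref{prp:criterion}.
\end{proof}

\begin{rem}
The rank $N$ cannot be bounded in Theorem \ref{thm:main}.
For fixed $N_0$, the image of the degree $n$ part of $\frf$ in
$\bigoplus_{N\leq N_0}U(\gl_N)^{\otimes 3}$ has dimension
bounded by a polynomial in $n$.
So some nonzero homogeneous $\psi$ of degree at least $2$ maps to zero,
and then so does $[x,\psi]$.
Elements of $\grt$ change sign when $x$ and $y$ are exchanged.
If both $\psi$ and $[x,\psi]$ did so, we would have $[x-y,\psi]=0$,
which is impossible. Hence we may assume that $\psi\notin\grt$.
For an associator $\Phi_0$, the series $\Phi_0e^\psi$ then satisfies
all two-bridge relations with $N\leq N_0$,
but by (A) it is not an associator.
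\end{rem}

\end{document}
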